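\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ib}{\overline{I}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ch}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Veronese syzygies and toric degenerations]
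{Veronese syzygies, toric degenerations, and the
Ottaviani--Paoletti conjecture in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ottaviani and Paoletti conjectured that the $d$-th Veronese embedding of
$\p^n$ satisfies property $N_{3d-3}$, and showed that this would be
optimal. We prove their conjecture over $\C$ for every $n$ and all
$d\geq d_0(n)$. The bound previously known for $n\geq 3$ and large $d$
was $N_{d+1}$. More generally, for any fixed twist and large $d$, we show
that the syzygies of weight two begin exactly where Ein and Lazarsfeld
predicted, and we confirm their prediction to leading order at both ends
of the other rows. The proof degenerates $\p^n$ to a chain of toric
varieties, using a convex function of the order of vanishing along a
hyperplane, and counts the factors of a syzygy over each lattice slice of
the moment polytope.
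\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper applies a technique from the theory of toric degenerations to
a question about free resolutions. We describe the question first and the
technique afterwards.

A very ample line bundle on a projective variety has \emph{property
$N_p$} if it defines a projectively normal embedding and the first $p$
steps in the minimal free resolution of the ideal are linear. Thus $N_1$
asks that the ideal be generated by quadrics, and $N_2$ asks in addition
that the relations among the quadrics be generated by linear ones. The
basic example is $\OO_{\p^n}(d)$. Green \cite{Green2} proved that it
satisfies $N_d$. Ottaviani and Paoletti \cite{OP} proved that it fails
$N_{3d-2}$ when $n\geq2$ and $d\geq3$, and conjectured that it satisfies
$N_{3d-3}$. The conjecture is known for $n=2$ \cite{Birkenhake,OP}, and
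for $d=3,4$ by work of Vu \cite{Vu3,Vu4}. For $n\geq3$ and large $d$, the
best result we know of is $N_{d+1}$, due to Bruns, Conca and R\"omer
\cite{BCR}.

Ein and Lazarsfeld \cite{EL} extended the conjecture to the whole
resolution. For each weight $q$ they found an interval of indices $p$ for
which there are $p$-th syzygies of weight $q$; see also \cite{EEL}. They
conjectured that there are none outside this interval. Park \cite{Park}
proved that there are no $p$-th syzygies of weight $q$ for $p$ below a
constant multiple of $d^{q-1}$, which is the predicted order of
magnitude. The orders of magnitude at both ends of the interval, for
arbitrary smooth varieties, are treated in \cite{Park2}. These results do
not give the predicted leading coefficients.

Our approach is suggested by the work of Hamilton, Harada and Kaveh
\cite{HHK} on geometric quantization. They use a valuation to degenerate
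a polarized variety to a toric one, as in \cite{Anderson}. They then
apply the deformation of \cite{BFMN}, which is driven by a convex
function on the moment polytope, to concentrate holomorphic sections over
lattice points. We use an algebraic form of the same idea for syzygies.
The valuation is the order of vanishing along a hyperplane, and we filter
the Koszul complex by a convex function of it. In the limit a syzygy has
a definite number of factors over each lattice slice of the moment
simplex, and we bound these numbers one slice at a time.

Our first result is the following.

\medskip
\noindent\textbf{Theorem A.}
For every $n\geq2$ there is an integer $d_0(n)$ such that, for
$d\geq d_0(n)$, the line bundle $\OO_{\p^n}(d)$ satisfies $N_p$ if and
only if $p\leq 3d-3$.
\medskip

The method also applies to twisted modules and to higher weights. The
precise form of the next statement is Theorem~\ref{thm:main}.

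\medskip
\noindent\textbf{Theorem B.}
Fix $n$ and a twist $b\geq0$, and let $d$ be large. The syzygies of
weight two begin exactly at the index conjectured by Ein and Lazarsfeld.
For $3\leq q\leq n$, those of weight $q$ begin within $O(d^{q-3})$ of the
conjectured index, which has order $d^{q-1}$. For $1\leq q\leq n-1$, they
end within $O(d^{n-q-1})$ of the conjectured index, whose distance from
the end of the resolution has order $d^{n-q}$.
\medskip

We do not prove either conjecture for all $d$. The integer $d_0$ depends
on $n$ and on the twist, and our argument does not compute it.

Only the strategy is taken from \cite{HHK}; no theorem of that paper is
needed. Several of our tools have other precedents. Degenerations
attached to regular subdivisions of a polytope are classical
\cite{Sturmfels}, and for $\p^2$ the ones used here go back to Ran
\cite{Ran}. Lemma~\ref{lem:weights} is the elementary half of the
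Borel--Weil theorem. Lemma~\ref{lem:rough} is a version of Park's
vanishing theorem which keeps track of the twist, and like Park's proof
it uses a moving hyperplane. The description of syzygies of weight one by
sheaves on powers of the variety, combined with Serre vanishing, follows
\cite{Green2,Voisin,ELY}.

In Section~\ref{sec:statement} we fix notation and state the main
theorem. Section~\ref{sec:degeneration} constructs the degeneration.
Section~\ref{sec:counting} compares the degrees $d$ and $d-1$ and obtains
the leading terms in all weights. Section~\ref{sec:proof} determines the
constant term in weight two and completes the proof.

Two questions remain. One is whether $d_0$ can be taken independent of
$n$, and ultimately equal to $3$ in Theorem~A. The other is whether
Proposition~\ref{prop:generation} has an analogue in higher weights,
which could remove the error term $O(d^{q-3})$ from Theorem~B.

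\section{Statement of the main theorem}\label{sec:statement}

We work over $\C$. Let $U=H^0(\p^n,\OO(1))$ and $V=S^dU$. For a graded
$\Sym V$-module $N=\bigoplus_{m\geq0}N_m$, let $\KK_j(N)$ be the Koszul
complex
\[
\Lambda^jV\otimes N_0\longrightarrow\Lambda^{j-1}V\otimes N_1
\longrightarrow\Lambda^{j-2}V\otimes N_2\longrightarrow\cdots,
\]
with $N_m$ in cohomological degree $m$. We denote its cohomology by
$H^q_j(N)$. For $b\in\Z$ put
\[
R(n,b;d)=\bigoplus_{m\geq0}S^{md+b}U,\qquad
K^q_j(n,b;d)=H^q_j\bigl(R(n,b;d)\bigr).
\]
The space of $p$-th syzygies of weight $q$ of $R(n,b;d)$ is
$K_{p,q}(n,b;d)=K^q_{p+q}(n,b;d)$. Property $N_p$ for $\OO_{\p^n}(d)$
means that $K_{i,q}(n,0;d)=0$ for all $i\leq p$ and $q\geq2$. The total
degree $j=p+q$ is the more convenient index for us, and we set
\[
\phi_q(n,b;d)=\min\{j\mid K^q_j(n,b;d)\neq0\},\qquad
\Phi_q(b;d)=\binom{d+q}{q}-\binom{d-b-1}{q},
\]
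with $\min\emptyset=\infty$. We recall the nonvanishing theorem.

\begin{theorem}[{\cite{EL,EEL}; see \cite[Theorem 2.1]{ELsurvey}}]
\label{thm:nonvanishing}
Let $b\geq0$, $0\leq q\leq n$ and $d\geq b+q+1$. Then
$K_{p,q}(n,b;d)\neq0$ whenever
\[
\Phi_q(b;d)-q\ \leq\ p\ \leq\
\binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{n+b}{q+b}-q-1 .
\]
\end{theorem}

The conjecture of Ein and Lazarsfeld \cite[Conjecture 2.3]{ELsurvey} is
that $K_{p,q}(n,b;d)=0$ for all other $p$. Our main result reads as
follows.

\begin{theorem}\label{thm:main}
Fix $n\geq2$ and $b\in\Z$. There are constants $d_0$ and $C$ such that
the following hold for all $d\geq d_0$.
\begin{enumerate}
\item If $b\geq-2$, then $K_{p,2}(n,b;d)=0$ for $p<\Phi_2(b;d)-2$.
\item If $3\leq q\leq n$ and $b\geq-q$, then $K_{p,q}(n,b;d)=0$ for
$p<\Phi_q(b;d)-Cd^{q-3}$.
\item If $1\leq q\leq n-1$, then $K_{p,q}(n,b;d)=0$ for
\[
p>\binom{d+n}{n}-\binom{d+n-q}{n-q}+Cd^{n-q-1}.
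\]
\end{enumerate}
\end{theorem}

\begin{remark}
The following picture motivates the proof but is not used in it. The
first syzygies of weight two come from plane cubics, and their total
degree is $\Phi_2(0;d)=3d$. A plane cubic meets a hyperplane in three
collinear points, and such triples account for the first syzygies of
weight one of $\OO(1)$ on the hyperplane. One may therefore hope that
every syzygy of weight two and small degree has at least three factors on
each slice of the simplex. We prove an inequality of this kind, which
gives $3d-O(1)$. The constant is then found by showing that the triples
on neighbouring slices coincide.
\end{remark}

We will use three standard facts. Let $M_d$ be the kernel of
$V\otimes\OO_{\p^n}\to\OO_{\p^n}(d)$. There is an exact sequence
\begin{equation}\label{eq:resolution}
0\to\Lambda^jM_d\to\Lambda^jV\otimes\OO\to\Lambda^{j-1}V\otimes\OO(d)
\to\Lambda^{j-2}V\otimes\OO(2d)\to\cdots .
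\end{equation}
This gives the first of the identities
\begin{equation}\label{eq:sheaf}
K^q_j(n,b;d)=
\begin{cases}
H^q\bigl(\p^n,\Lambda^jM_d(b)\bigr)&\text{if }b\geq0,\\
K^{q-1}_{j-1}(n,b+d;d)&\text{if }b<0,
\end{cases}
\end{equation}
and the second is a shift of the grading. Finally, for $d>|b|+n+1$,
Green's duality theorem \cite{Green1} (see also \cite[Section 3]{EL})
states that
\begin{equation}\label{eq:duality}
K^q_j(n,b;d)^*\cong K^{n+1-q}_{\dim V-j}(n,-n-1-b;d).
\end{equation}

\section{Degeneration of the Koszul complex}\label{sec:degeneration}

Fix $0\neq x\in U$. Let $Y=\{x=0\}\cong\p^{n-1}$ and
$Q=U/\C x=H^0(Y,\OO(1))$. Let $G=\GL(U)$, and let $P\subset G$ be the
stabilizer of the line $\C x$. We write $\ch{x^\beta}$ for the $\beta$-th
tensor power of this line, and regard $\GL(Q)$-modules as $P$-modules.
Representations are rational and finite-dimensional.

\subsection{Negligible modules}

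Our degeneration is equivariant for $P$ but not for $G$, and it creates
many new syzygies. The following notion separates them from the ones that
come from $\p^n$.

\begin{definition}
A $P$-module $T$ is \emph{negligible} if every $P$-linear map
$T\to\ch{x}\otimes W$, with $W$ a $G$-module, is zero.
\end{definition}

Quotients and extensions of negligible modules are negligible. Submodules
need not be.

\begin{lemma}\label{lem:weights}
Let $A$ be a $\GL(Q)$-module, let $W$ and $W'$ be $G$-modules, and let
$\psi\colon A\otimes\ch{x^\beta}\otimes W'\to\ch{x}\otimes W$ be
$P$-linear. Let $a\in A$ be a weight vector with respect to a basis of
$Q$, and suppose that its weight in some basis element $y$ is at least
$\beta$. Then $\psi$ vanishes on $a\otimes x^\beta\otimes W'$.

In particular, if $A$ is homogeneous of degree at least $n\beta$, then
$A\otimes\ch{x^\beta}\otimes W'$ is negligible.
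\end{lemma}

\begin{proof}
Lift the basis of $Q$ to $U$. Regard $\psi$ as a $P$-linear map from
$A\otimes\ch{x^{\beta-1}}$ to the $G$-module $\operatorname{Hom}(W',W)$,
and let $v$ be the image of $a\otimes x^{\beta-1}$. The operator
$x\,\partial/\partial y$ belongs to the Lie algebra of $P$ and acts by
zero on the source, so it kills $v$. If $v\neq0$, then $v$ is a highest
weight vector for the copy of $\mathfrak{sl}_2$ acting on $x$ and $y$.
Its weight in $x$, which is $\beta-1$, must then be at least its weight
in $y$. Hence $v=0$. The last assertion follows because $\dim Q=n$.
\end{proof}

\subsection{A preliminary vanishing theorem}

\begin{lemma}\label{lem:rough}
Let $n,i\geq1$, $c\geq0$ and $d\geq d'\geq1$. If
\[
H^i\bigl(\p^n,\Lambda^aM_d\otimes\Lambda^{a'}M_{d'}(c)\bigr)\neq0,
\]
then $a+a'\geq(c+i+1)(d'/n)^{i-1}$.
\end{lemma}

\begin{proof}
Put $\mathcal E=\Lambda^aM_d\otimes\Lambda^{a'}M_{d'}$. The bundles $M_d$
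and $M_{d'}$ are $1$-regular. Regularity is subadditive for tensor
products of vector bundles \cite[Proposition 1.8.9]{PAG}, so $\mathcal E$
is $(a+a')$-regular. This proves the case $i=1$.

Let $i\geq2$, so that $n\geq2$, and argue by induction on $i$. Increasing
$c$ strengthens the conclusion, so by Serre vanishing we may assume that
$H^i(\mathcal E(c+1))=0$. The $P$-linear connecting map
\[
H^{i-1}\bigl(Y,\mathcal E(c+1)|_Y\bigr)\longrightarrow
\ch{x}\otimes H^i\bigl(\p^n,\mathcal E(c)\bigr)
\]
is then surjective, so its source is not negligible. Let $M^Y_d$ be the
kernel bundle of $\OO_Y(d)$. The sequence
\[
0\to\ch{x}\otimes S^{d-1}U\otimes\OO_Y\to M_d|_Y\to M^Y_d\to0
\]
is $P$-equivariant, and it splits as a sequence of bundles. The source of
the connecting map therefore has a $P$-stable filtration with quotients
\[
H^{i-1}\bigl(Y,\Lambda^sM^Y_d\otimes\Lambda^{s'}M^Y_{d'}(c+1)\bigr)
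\otimes\ch{x^{a+a'-s-s'}}\otimes W_{s,s'},
\]
where each $W_{s,s'}$ is a $G$-module. One of these quotients is not
negligible. Its first factor is a nonzero $\GL(Q)$-module of degree
$sd+s'd'+c+1$. Lemma~\ref{lem:weights} gives $n(a+a')\geq(s+s')d'$, and
the induction hypothesis gives $s+s'\geq(c+i+1)(d'/n)^{i-2}$.
\end{proof}

Together with \eqref{eq:sheaf}, the lemma shows that
\begin{equation}\label{eq:weightone}
\phi_1(n,b;d)\geq\max\{b+2,1\}.
\end{equation}
It also shows that for fixed $n$, $q\geq2$ and $b\in\Z$ there is a
$\gamma>0$ with
\begin{equation}\label{eq:order}
\phi_q(n,b;d)\geq\gamma d^{q-1}\qquad\text{for }d\gg0 .
\end{equation}

\subsection{The convex function}\label{ss:convex}

From now on $n\geq2$. Fix $b\in\Z$ and $k\geq1$, and let $d>k+|b|+1$. Put
\[
N=R(n,b+1;d),\qquad I=x\cdot R(n,b;d)\subset N .
\]
Thus $H^q_j(I)=\ch{x}\otimes K^q_j(n,b;d)$ and $N/I=R(n-1,b+1;d)$.
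Consider the convex, positively homogeneous function
\[
w(m,a)=\sum_{l=1}^k\max\{lm-a,0\}.
\]
We assign the \emph{height} $w(m,a)$ to an element of $N_m$ which
vanishes to order exactly $a$ along $Y$. An element of $V$ of order $a$
has height $w(1,a)$. Since $w$ is non-increasing in $a$, the elements of
height at most a given number form a $P$-stable subspace of $N_m$, and
likewise of $V$. Since $w$ is subadditive, the complexes $\KK_j(I)\subset
\KK_j(N)$ are filtered by total height.

Let $\Vb$, $\Nb$ and $\Ib$ be the associated graded objects. The
associated graded complexes are the Koszul complexes of $\Ib$ and $\Nb$
over $\Sym\Vb$, for which we use the same notation $\KK_j$ and $H^q_j$.
If we put
\[
V_i=x^iS^{d-i}U,\qquad F_i=V_i/V_{i+1}=\ch{x^i}\otimes S^{d-i}Q,
\]
then $\Vb=F_0\oplus\dots\oplus F_{k-1}\oplus V_k$.

To describe $\Nb$, complete $x$ to a basis of $U$. The \emph{slope} of a
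monomial of $N_m$ with $x$-exponent $a$ is $a/m\in[0,\infty]$, and the
slope of a monomial of $V$ is its $x$-exponent. We call the intervals
$[0,1],\dots,[k-1,k],[k,\infty]$ \emph{cells}. Monomials with $m=a=0$
have no slope and are considered to lie in every cell. The formula for
$w$ shows that the product of a monomial of $\Vb$ and a monomial of $\Nb$
is the usual one if their slopes lie in a common cell, and is zero
otherwise. Geometrically, $\p^n$ has degenerated to a chain of $k$ toric
$\p^1$-bundles over $Y$, followed by a copy of $\p^n$ embedded by
$\OO(d-k)$.

The complexes $\KK_j(\Nb)$ are graded by multidegrees
$\jj=(j_0,\dots,j_k)$ with $\sum j_i=j$. Let $\mathbf e_0,\dots,
\mathbf e_k$ be the unit vectors. We give $F_i$ the multidegree
$\mathbf e_i$ for $i<k$, and $V_k$ the multidegree $\mathbf e_k$. A
monomial of $\Nb_m$ has multidegree
$((i+1)m-a)\mathbf e_i+(a-im)\mathbf e_{i+1}$ if it lies in the cell
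$[i,i+1]$, and $m\mathbf e_k$ if it lies in the last cell. This grading
is preserved by $P$ and by the differential, and it refines the grading
by height. We write $H^q_\jj$ for the corresponding summands of the
cohomology.

For an interval $J$ with endpoints in $\{0,\dots,k,\infty\}$, let $\Nb_J$
be the subquotient of $\Nb$ spanned by the monomials with slope in $J$.
The monomials with $m=a=0$ are included exactly when $J$ is closed. If
$J'\subset J$ is relatively open, then $\Nb_{J'}$ is a $P$-stable
submodule of $\Nb_J$. We have $\Ib=\Nb_{(0,\infty]}$. Dividing by powers
of $x$ gives isomorphisms
\begin{equation}\label{eq:pieces}
\begin{gathered}
\Nb_{(k,\infty]}\cong R(n,b;d-k),\qquad
\Nb_{[k,\infty]}\cong R(n,b+1;d-k),\\
\Nb_{[i,i]}\cong R(n-1,b+1;d-i)\qquad(0\leq i<k).
\end{gathered}
\end{equation}
Only the summand $V_k$ of $\Vb$ acts nontrivially on the first two
modules, and only $F_i$ acts nontrivially on the third. For example,
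\[
H^q_\jj(\Nb_{(k,\infty]})\cong
K^q_{j_k}(n,b;d-k)\otimes\bigotimes_{i<k}\Lambda^{j_i}F_i .
\]

\subsection{The bounded cells}

The $\p^1$-bundles in the chain do have syzygies in the range that
interests us. We now show that these are negligible.

\begin{lemma}\label{lem:cells}
Fix $n,b,k$, an integer $q\geq2$ and a constant $C$. Let $J=[0,i)$ or
$J=(0,i]$, where $1\leq i\leq k$. For $d\gg0$ and all $j\leq Cd^{q-1}$,
the following hold.
\begin{enumerate}
\item $H^{q+1}_j(\Nb_J)=0$.
\item $H^q_j(\Nb_J)$ is negligible.
\item If $i<k$, then $H^q_\jj(\Nb_J)=0$ whenever
$j_0+\dots+j_{k-1}\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Nb_J$ has a $P$-stable, multigraded filtration whose
quotients are the modules $B=\Nb_{[l,l+1)}$, or $B=\Nb_{(l,l+1]}$, for
$0\leq l<i$. It suffices to prove the three assertions for each $B$. This
is clear for (1) and (3). For (2), note that once (1) is known, the long
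exact sequences express $H^q_j(\Nb_J)$ as an iterated extension of
quotients of the modules $H^q_j(B)$.

The action of $\Vb$ on $B$ factors through its quotient
$F_l\oplus F_{l+1}$. Omitting powers of $x$, we have
\[
\Nb_{[l,l+1)}=\bigoplus_{m\geq1,\ m'\geq0}S^{m(d-l)+m'(d-l-1)+b+1}Q .
\]
Consider the Koszul complex of this module over
$\Sym(F_l\oplus F_{l+1})$ in bidegree $(s,s')$. Up to a shift by one, it
consists of the global sections of a twisted tensor product of two
resolutions \eqref{eq:resolution} on $Y$. Its $r$-th cohomology is
therefore
\[
A^r_{s,s'}=H^{r-1}\bigl(Y,\Lambda^{s-1}M^Y_{d-l}\otimes
\Lambda^{s'}M^Y_{d-l-1}(d-l+b+1)\bigr).
\]
For $B=\Nb_{(l,l+1]}$ the same argument gives
\[
A^r_{s,s'}=H^{r-1}\bigl(Y,\Lambda^{s}M^Y_{d-l}\otimes
\Lambda^{s'-1}M^Y_{d-l-1}(d-l+b)\bigr).
\]
In both cases the twist is $d+O(1)$. By Lemma~\ref{lem:rough} there is a
$\gamma>0$ such that, for $d\gg0$ and $r\in\{q,q+1\}$,
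\begin{equation}\label{eq:many}
A^r_{s,s'}\neq0\quad\Longrightarrow\quad s+s'\geq\gamma d^{r-1}.
\end{equation}

The kernel of $\Vb\to F_l\oplus F_{l+1}$ contributes a tensor factor with
zero differential. Hence $H^r_j(B)$ has a $P$-stable filtration with
quotients
\[
A^r_{s_l,s_{l+1}}\otimes
\bigotimes_{\substack{0\leq t\leq k\\ t\neq l,l+1}}\Lambda^{s_t}F_t
\otimes\Lambda^{s_{k+1}}V_{k+1},\qquad s_0+\dots+s_{k+1}=j.
\]
Assertions (1) and (3) now follow from \eqref{eq:many}. For (2), take
$r=q$. Each nonzero quotient has the form
$A\otimes\ch{x^\beta}\otimes W'$ of Lemma~\ref{lem:weights}, with
\[
\beta=\sum_t t\,s_t\leq(k+1)Cd^{q-1},\qquad
\deg A\geq\gamma d^{q-1}(d-k)+b+1 .
\]
It is therefore negligible for $d\gg0$.
\end{proof}

\section{Counting factors on the slices}\label{sec:counting}

We keep the notation of Section~\ref{ss:convex}. Monomial bases identify
the complexes $\KK_j(N/I)$ and $\KK_j(\Nb/\Ib)=\KK_j(\Nb_{[0,0]})$. With
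this identification, which is not $P$-equivariant, the two connecting
maps
\[
\Theta\colon H^{q-1}_j(N/I)\to H^q_j(I),\qquad
\delta\colon H^{q-1}_j(\Nb_{[0,0]})\to H^q_j(\Ib)
\]
have the same source. The next proposition says that a syzygy of $\p^n$
can be seen from both ends of the chain.

\begin{proposition}\label{prop:ends}
Fix $n,b,k$, an integer $q\geq2$ and a constant $C$, and let $d\gg0$.
Suppose that $K^q_j(n,b;d)\neq0$, where
\[
j\leq Cd^{q-1},\qquad j<\phi_q(n,b+1;d),\qquad j<\phi_q(n,b+1;d-k).
\]
Then there are a multidegree $\jj$ of total degree $j$ and a linear map
$\rho\colon H^q_\jj(\Ib)\to H^q_j(I)$ such that:
\begin{enumerate}
\item $j_k\geq\phi_q(n,b;d-k)$;
\item the maps $\rho\circ\delta$ and $\Theta$ agree on
$H^{q-1}_\jj(\Nb_{[0,0]})$, and they are not zero there.
\end{enumerate}
In particular, $j_0\geq\phi_{q-1}(n-1,b+1;d)$.
\end{proposition}

\begin{proof}
By \eqref{eq:order} and \eqref{eq:pieces} we have
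$H^{q+1}_j(\Nb_{(k,\infty]})=0$. Lemma~\ref{lem:cells}(1) then gives
$H^{q+1}_j(\Ib)=0$. Let $\KK_{\leq h}\subset\KK_j(I)$ be the subcomplex
of height at most $h$. By induction on $h$, we have
$H^{q+1}(\KK_{\leq h})=0$ for all $h$. Hence the sequence
\[
H^q(\KK_{\leq h-1})\to H^q(\KK_{\leq h})\to
H^q(\KK_{\leq h}/\KK_{\leq h-1})\to0
\]
is exact. Take the least $h$ for which $H^q(\KK_{\leq h})\to H^q_j(I)$ is
nonzero. This map descends to the part of $H^q_j(\Ib)$ of height $h$.
Choose a multidegree $\jj$ of height $h$ on which it does not vanish. We
obtain a nonzero $P$-linear map
\[
\rho\colon H^q_\jj(\Ib)\longrightarrow
H^q_j(I)=\ch{x}\otimes K^q_j(n,b;d).
\]

Consider first the exact sequence
\[
H^q_\jj(\Nb_{(k,\infty]})\to H^q_\jj(\Ib)\to H^q_\jj(\Nb_{(0,k]})\to0 .
\]
The third term is negligible by Lemma~\ref{lem:cells}(2), so $\rho$ does
not factor through it. Thus the first term is nonzero, and (1) follows
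from \eqref{eq:pieces}.

Next, $K^q_s(n-1,b+1;d)$ is the part of $K^q_s(n,b+1;d)$ of weight zero
in $x$, so it vanishes for $s\leq j$. Our hypotheses and
\eqref{eq:pieces} therefore give
\[
H^q_j(\Nb_{[0,0]})=0,\qquad H^q_j(\Nb_{[k,\infty]})=0 .
\]
By the first equality, the cokernel of $\delta$ in multidegree $\jj$ is
$H^q_\jj(\Nb)$. By the second, this is a quotient of
$H^q_\jj(\Nb_{[0,k)})$, and so it is negligible. Hence
$\rho\circ\delta\neq0$.

Finally, let $\alpha$ be a cycle of $\KK_j(\Nb_{[0,0]})$ of multidegree
$\jj$. Let $\tilde\alpha\in\KK_j(N)$ have the same expression in the
monomial basis. Its differential lies in $\KK_{\leq h}$ and represents
$\Theta[\alpha]$. The image of this differential in
$\KK_{\leq h}/\KK_{\leq h-1}$ represents $\delta[\alpha]$. Thus
$\rho\delta[\alpha]=\Theta[\alpha]$, which proves (2). The last assertion
follows from (2) and \eqref{eq:pieces}.
\end{proof}

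Taking $k=1$, we obtain a recursive inequality.

\begin{corollary}\label{cor:recursion}
Fix $n\geq2$, $q\geq2$, $b\in\Z$ and $C$. For $d\gg0$, the number
$\phi_q(n,b;d)$ is at least the minimum of
\[
Cd^{q-1},\qquad\phi_q(n,b+1;d),\qquad\phi_q(n,b+1;d-1)
\]
and
\[
\phi_q(n,b;d-1)+\phi_{q-1}(n-1,b+1;d).
\]
\end{corollary}

This is enough to find the leading coefficients.

\begin{proposition}\label{prop:leading}
Let $1\leq q\leq n$ and $b\in\Z$, and let $\mu$ be an integer with
$1\leq\mu\leq\max\{b+q+1,1\}$. There is a positive integer $c$ such that
\[
\phi_q(n,b;d)\geq\mu\binom{d-c}{q-1}\qquad\text{for all }d\geq c .
\]
\end{proposition}

\begin{proof}
We fix $\mu$ and use induction on $q$. The case $q=1$ is
\eqref{eq:weightone}. Let $q\geq2$. For $b\geq\mu n^{q-1}$ the assertion
follows from Lemma~\ref{lem:rough}, so we may also use descending
induction on $b$. The hypothesis on $\mu$ is inherited by the triples
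$(q,n,b+1)$ and $(q-1,n-1,b+1)$. Choose $c$ strictly larger than the
constants for these two triples, and so large that
Corollary~\ref{cor:recursion} holds with $C=\mu$ for $d\geq c$.

We now argue by induction on $d$. There is nothing to prove for $d=c$.
For $d>c$, the first three numbers in Corollary~\ref{cor:recursion} are
at least $\mu\binom{d-c}{q-1}$. The fourth is at least
\[
\mu\binom{d-1-c}{q-1}+\mu\binom{d-1-c}{q-2}=\mu\binom{d-c}{q-1}.
\qedhere
\]
\end{proof}

For $b\geq-q$ we define the \emph{defect}
\[
\epsilon_q(n,b;d)=\max\{\Phi_q(b;d)-\phi_q(n,b;d),\,0\}.
\]
Since $\Phi_1(b;d)=b+2$, we have $\epsilon_1=0$ by \eqref{eq:weightone}.

\begin{corollary}\label{cor:defect}
Let $2\leq q\leq n$ and $b\geq-q$. For $d\gg0$,
\[
\epsilon_q(n,b;d)\leq\epsilon_q(n,b;d-1)+\epsilon_{q-1}(n-1,b+1;d).
\]
In particular, $\epsilon_2(n,b;d)$ is independent of $d$ for $d\gg0$.
\end{corollary}

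\begin{proof}
The leading term of $\Phi_q(b;d)$ is $(b+q+1)d^{q-1}/(q-1)!$. Apply
Corollary~\ref{cor:recursion} with $C=b+q+2$. By
Proposition~\ref{prop:leading}, the first three numbers there exceed
$\Phi_q(b;d)$ for $d\gg0$. The inequality now follows from Pascal's rule
in the form
\[
\Phi_q(b;d)=\Phi_q(b;d-1)+\Phi_{q-1}(b+1;d).
\]
For $q=2$ it says that a sequence of nonnegative integers is eventually
non-increasing.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to show that the eventual value of $\epsilon_2$ is zero. We
exhibit explicit syzygies of weight one on $Y$ which generate all others
modulo relations between the slices. If the defect were positive,
Lemma~\ref{lem:weights} would force $\Theta$ to kill these generators.

\subsection{Syzygies of collinear points}

Until the last proof of the paper we assume $b\geq-1$, and we put
\[
e=b+3\geq2,\qquad k=e(n-1)+2 .
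\]
Then $\Phi_2(b;d)=ed+e-\binom e2$. Let
\[
K=K^1_e(n-1,e-2;d),\qquad E=\bigotimes_{i=1}^{k-1}\Lambda^eF_i,\qquad
\jj^\circ=(e,\dots,e,0),
\]
so that $H^1_{\jj^\circ}(\Nb_{[0,0]})=K\otimes E$. Let
$\mathcal R\subset K\otimes E$ be the sum of the images of the groups
$H^1_{\jj^\circ}(\Nb_{[0,i)})$ for $1\leq i\leq k-1$.

For linearly independent $y,z\in Q$ and $d\geq e$, put $m_s=y^{d-s}z^s$
and
\[
f^{(d)}_{y,z}=\sum_{s=0}^{e-1}(-1)^s\,
m_0\wedge\dots\wedge\widehat{m_s}\wedge\dots\wedge m_{e-1}
\otimes y^{d-s-1}z^{s+e-1}.
\]
This is the formal Koszul differential of
$m_0\wedge\dots\wedge m_{e-1}\otimes z^{e-1}/y$. It is therefore a cycle,
and it defines a class in $K$. Its weight in $y$ is
\begin{equation}\label{eq:yweight}
ed-\binom e2-1=\Phi_2(b;d)-e-1 .
\end{equation}

\begin{proposition}\label{prop:generation}
For $d\gg0$, the space $K\otimes E$ is spanned by $\mathcal R$ and the
subspaces $f^{(d)}_{y,z}\otimes E$.
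\end{proposition}

We begin with the affine version. Let $u$ and $u_{is}$, for $0\leq i<k$
and $1\leq s\leq e$, be variable points of $\C^{n-1}$. Let $\Gamma_i$ be
the unordered $e$-tuple $\{u_{i1},\dots,u_{ie}\}$, and let $A$ be the
polynomial ring in the coordinates of all the $u_{is}$. Let
$\mathfrak d_i\subset A[u]$ be the product of the ideals of the $e$
diagonals $\{u=u_{is}\}$. Define the $A$-module
\[
D=A[u]\big/\bigl(\mathfrak d_0+\dots+\mathfrak d_{k-1}
+A[u]_{\leq e-2}\bigr),
\]
where the last summand consists of the polynomials of degree at most
$e-2$ in $u$. A product of $k$ symmetric groups acts on $D$, each factor
permuting the points of one $\Gamma_i$. We call an element
\emph{alternating} if each factor acts on it by the sign character. For a
linear form $\ell$ on $\C^{n-1}$, put
\[
\theta_\ell=\ell(u)^{e-1}\prod_{s<t}\ell(u_{0t}-u_{0s}).
\]

\begin{lemma}\label{lem:local}
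The module $D$ is supported on the locus
$\Gamma_0=\dots=\Gamma_{k-1}$. Its alternating part is spanned over $\C$
by the elements $\theta_\ell\,g$, where $g$ is a polynomial in the points
of $\Gamma_1,\dots,\Gamma_{k-1}$ only, alternating in each of these
tuples.
\end{lemma}

\begin{proof}
Fix $\ell$, and let $\chi_i(T)=\prod_s(T-\ell(u_{is}))$. Then
$\chi_i(\ell(u))\in\mathfrak d_i$. Division by $\chi_0$ shows that every
power of $\ell(u)$ lies in $A\,\ell(u)^{e-1}\subset D$. Hence $D$ is
generated by the forms of degree $e-1$ in $u$.

Write $\chi_0-\chi_i=\sum_{r=1}^ea_{ir}T^{e-r}$. Multiply by $T^{r-1}$
and substitute $T=\ell(u)$. By induction on $r$ we find that
\begin{equation}\label{eq:transfer}
a_{ir}\,\ell(u)^{e-1}=0\quad\text{in }D\qquad(1\leq r\leq e).
\end{equation}
At a point where $\Gamma_0\neq\Gamma_i$, some $a_{ir}$ is nonzero for
general $\ell$. The powers $\ell(u)^{e-1}$ with $\ell$ general span the
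forms of degree $e-1$. This proves the assertion about the support.

Next take the element $\prod_s(\ell_s(u)-\ell_s(u_{0s}))$ of
$\mathfrak d_0$, and subtract the product obtained by interchanging two
of the linear forms $\ell_s$. The terms of degree $e$ in $u$ cancel. The
terms of degree $e-1$ give
\begin{equation}\label{eq:swap}
h(u)\,\ell(u)\,\ell'(v)=h(u)\,\ell'(u)\,\ell(v)\quad\text{in }D,
\end{equation}
for all linear forms $\ell,\ell'$, all forms $h$ of degree $e-2$, and all
differences $v=u_{0s}-u_{0t}$. Thus, if $v_1,\dots,v_r$ are such
differences, the class of
\[
\ell_1(u)\cdots\ell_{e-1}(u)\,\ell_e(v_1)\cdots\ell_{e+r-1}(v_r)
\]
is a symmetric multilinear function of all the $\ell_s$. By polarization,
it is a linear combination of classes in which all the $\ell_s$ are
equal.

Let $c_i$ be the centroid of $\Gamma_i$. Polynomials in the points of
$\Gamma_0$ are generated by the coordinates of $c_0$ and of the
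differences. After antisymmetrizing, we conclude that the alternating
part of $D$ is spanned by elements
\begin{equation}\label{eq:span}
\kappa(c_0)\,\sigma\bigl(\ell(u_{01}),\dots,\ell(u_{0e})\bigr)\,
\theta_\ell\,g,
\end{equation}
where $\kappa$ is a polynomial, $\sigma$ is a symmetric polynomial, and
$g$ is as in the statement.

By \eqref{eq:transfer} with $i=1$, we may replace the points $u_{0s}$ by
$u_{1s}$ in the argument of $\sigma$. To treat $\kappa$, put
$\Delta=c_0-c_1$. The case $r=1$ of \eqref{eq:transfer} says that
$\ell(\Delta)\ell(u)^{e-1}=0$ for all $\ell$. Differentiating with
respect to $\ell$ in the direction $\ell'$, we get
\[
\ell'(\Delta)\,\ell(u)^{e-1}
+(e-1)\,\ell(\Delta)\,\ell'(u)\,\ell(u)^{e-2}=0 .
\]
Multiply by $\ell(v)$, where $v=u_{02}-u_{01}$. By \eqref{eq:swap}, the
second term becomes $(e-1)\ell'(v)\ell(\Delta)\ell(u)^{e-1}$, which is
zero. Hence $\ell'(\Delta)\theta_\ell=0$ for all $\ell$ and $\ell'$. So
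we may also replace $c_0$ by $c_1$ in \eqref{eq:span}. Both $\kappa$ and
$\sigma$ can then be absorbed into $g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
We first translate the statement into one about coherent sheaves. Let
$\Sigma=\Sym^eY$, a projective variety of dimension $k-2$. The line
bundle $\OO(1,\dots,1)$ on $Y^e$ descends to an ample line bundle $\NN$
on $\Sigma$. Let $\NN_0,\dots,\NN_{k-1}$ be its pullbacks to $\Sigma^k$,
and put
\[
\LL'_d=\bigotimes_{i=1}^{k-1}\NN_i^{\,d-i},\qquad
\LL_d=\NN_0^{\,d}\otimes\LL'_d .
\]
Denote the points of $Y\times(Y^e)^k$ by $(u,(u_{is}))$. Let $\Xi_i$ be
the subscheme defined by the product of the ideals of the diagonals
$\{u=u_{is}\}$, $1\leq s\leq e$. Let $\Xi$ be defined by the product of
the ideals of all the $\Xi_i$. For a subscheme $Z\subset\Xi$ invariant
under the symmetric groups, let $[Z]$ be the alternating part of the
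direct image of $\OO_Z\otimes\OO_Y(e-2)$ under the finite map
$Z\to\Sigma^k$. Let $\mathcal A$ be the sheaf of alternating functions on
$\Sigma^k$. Define
\begin{align*}
\mathcal Q&=\operatorname{coker}\bigl(S^{e-2}Q\otimes\mathcal A
\to[\Xi_0]\bigr),\\
\FF&=\operatorname{coker}\bigl(S^{e-2}Q\otimes\mathcal A
\to[\Xi_0\cap\dots\cap\Xi_{k-1}]\bigr),\\
\mathcal G_i&=\ker\bigl([\Xi]\to[\Xi_i]\bigr).
\end{align*}
These sheaves do not depend on $d$, and there is an exact sequence
\begin{equation}\label{eq:presentation}
\bigoplus_{i=1}^{k-1}\mathcal G_i\longrightarrow\mathcal Q
\longrightarrow\FF\longrightarrow0 .
\end{equation}

We identify $\Lambda^eF_i$ with the alternating polynomials of degree
$d-i$ in each of $u_{i1},\dots,u_{ie}$. A $1$-cochain of multidegree
$\jj^\circ$ for $\Nb_{[0,k-1]}$ is then a tuple $(f_0,\dots,f_{k-1})$ of
multihomogeneous polynomials. In $f_i$, the point $u_{i1}$ carries the
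factor from the module, and $f_i$ is alternating in
$u_{i2},\dots,u_{ie}$ and in each of the other tuples. With the Koszul
signs absorbed into this identification, the cycle conditions are
\begin{equation}\label{eq:cycle}
f_i=0\ \text{ on }\{u_{i1}=u_{i2}\},\qquad
f_i=f_{i+1}\ \text{ on }\{u_{i1}=u_{i+1,1}\}.
\end{equation}

The diagonals $\{u=u_{0s}\}$ are locally defined by disjoint subsets of a
coordinate system. Hence a function on $\Xi_0$ is the same as a
collection of functions on these diagonals which agree on their pairwise
intersections. It follows that restriction to $\{u=u_{01}\}$ identifies
$H^0([\Xi_0]\otimes\LL_d)$ with the $1$-cycles of multidegree $\jj^\circ$
for $\Nb_{[0,0]}$. The image of
$H^0(S^{e-2}Q\otimes\mathcal A\otimes\LL_d)$ consists of the boundaries.
Serre vanishing thus gives
\[
H^0(\mathcal Q\otimes\LL_d)=K\otimes E\qquad\text{for }d\gg0 .
\]
Similarly, the restrictions of a section of $[\Xi]\otimes\LL_d$ to the
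diagonals $\{u=u_{i1}\}$ satisfy \eqref{eq:cycle}. For a section of
$\mathcal G_i\otimes\LL_d$ we have $f_i=0$, so that
$(f_0,\dots,f_{i-1})$ is a cycle for $\Nb_{[0,i)}$. By
\eqref{eq:presentation} and Serre vanishing, the kernel of
$K\otimes E\to H^0(\FF\otimes\LL_d)$ is therefore contained in
$\mathcal R$ for $d\gg0$. It now suffices to show that the subspaces
$f^{(d)}_{y,z}\otimes E$ span $H^0(\FF\otimes\LL_d)$.

For $0\neq y\in Q$, let $\hat y=\prod_sy(u_{0s})$, a section of $\NN_0$.
Let $O_y\subset\Sigma$ be the affine open set of tuples which avoid the
hyperplane $y=0$. The sets $O_y^k$ cover $\Sigma^k$, and
$H^0(O_y^k,\FF)$ is the alternating part of the module $D$. By
Lemma~\ref{lem:local}, the sheaf $\FF$ is supported set-theoretically on
the diagonal of $\Sigma^k$.

Let $\pi\colon\Sigma^k\to\Sigma^{k-1}$ forget $\Gamma_0$; it is finite on
the support of $\FF$. Let $\mathcal A'$ be the sheaf of alternating
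functions on $\Sigma^{k-1}$, and let $B_y$ be the span of the cycles
$f^{(e)}_{y,z}$ as $z$ varies. Multiplication gives a map
\[
B_y\otimes\mathcal A'\longrightarrow\pi_*(\FF\otimes\NN_0^{\,e}),
\]
whose image we call $\FF_y$. In the chart $y\neq0$, the cycle
$f^{(e)}_{y,z}$ becomes $\theta_{z/y}$ up to a nonzero constant.
Lemma~\ref{lem:local} thus says that this map is surjective over
$O_y^{k-1}$. If $\mathfrak a$ is the annihilator of its cokernel, then
$\FF/\mathfrak a\FF$ is supported in $\{\hat y=0\}$. Consequently, for
$h\gg0$,
\begin{equation}\label{eq:power}
\hat y^{\,h}\cdot\pi_*(\FF\otimes\NN_0^{\,e-h})\ \subset\
\mathfrak a\,\pi_*(\FF\otimes\NN_0^{\,e})\ \subset\ \FF_y .
\end{equation}

Choose $y_1,\dots,y_r$ so that the sets $O_{y_s}$ cover $\Sigma$, and
choose $h$ so that \eqref{eq:power} holds for each of them. Put
$t=d-e+h$. The sections $\hat y_1^{\,t},\dots,\hat y_r^{\,t}$ have no
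common zero, so their Koszul complex is exact. Hence the map
\begin{equation}\label{eq:onto}
(\hat y_s^{\,t})_s\colon\ \bigoplus_{s=1}^r
H^0(\FF\otimes\NN_0^{\,e-h}\otimes\LL'_d)\longrightarrow
H^0(\FF\otimes\LL_d)
\end{equation}
is surjective, provided that
\[
H^i\bigl(\FF\otimes\LL_d\otimes\NN_0^{-(i+1)t}\bigr)=0
\qquad\text{for }1\leq i\leq\dim\Sigma=k-2 .
\]
The sheaf $\FF$ has a finite filtration whose quotients are sheaves on
the reduced diagonal. On the diagonal, the line bundle above is a power
of $\NN$ with exponent $(k-1-i)d+O(1)$. The required vanishing therefore
holds for $d\gg0$.

By \eqref{eq:onto} and \eqref{eq:power}, every section of
$\FF\otimes\LL_d$ has the form $\sum_s\hat y_s^{\,d-e}\xi_s$ with
$\xi_s\in H^0(\Sigma^{k-1},\FF_{y_s}\otimes\LL'_d)$. By Serre vanishing
on $\Sigma^{k-1}$, the section $\xi_s$ lifts to
\[
B_{y_s}\otimes H^0(\mathcal A'\otimes\LL'_d)=B_{y_s}\otimes E
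\]
for $d\gg0$. Since $\hat y^{\,d-e}f^{(e)}_{y,z}=f^{(d)}_{y,z}$, this
proves the proposition.
\end{proof}

\subsection{Vanishing of the defect}

\begin{proposition}\label{prop:exact}
For $n\geq2$ and $b\geq-1$, we have $\epsilon_2(n,b;d)=0$ when $d\gg0$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:defect}, the defect is eventually constant. Suppose
that this constant is positive. For $d\gg0$, the number
$j=\phi_2(n,b;d)$ then satisfies
\begin{equation}\label{eq:stable}
j\leq\Phi_2(b;d)-1,\qquad\phi_2(n,b;d-k)=j-ke .
\end{equation}
By Proposition~\ref{prop:leading} we have
$\phi_2(n,b+1;d)\geq(e+1)d-O(1)$. So Proposition~\ref{prop:ends} applies
with $q=2$ and $C=ke$. Let $\jj$ and $\rho$ be as in that proposition.
Its first assertion and \eqref{eq:stable} give
\begin{equation}\label{eq:outer}
j_0+\dots+j_{k-1}\leq ke .
\end{equation}

We claim that $j_i\geq e$ for each $i<k$. For $i=0$ this follows from
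Proposition~\ref{prop:ends} and \eqref{eq:weightone}. Suppose that
$j_i<e$ for some $1\leq i<k$. Then $H^1_\jj(\Nb_{[i,i]})=0$ by
\eqref{eq:weightone} and \eqref{eq:pieces}. Also
$H^2_\jj(\Nb_{(0,i]})=0$ by \eqref{eq:outer} and
Lemma~\ref{lem:cells}(3). Therefore both maps
\[
H^1_\jj(\Nb_{[0,i)})\longrightarrow H^1_\jj(\Nb_{[0,i]})
\longrightarrow H^1_\jj(\Nb_{[0,0]})
\]
are surjective. As $\Nb_{[0,i)}$ is a submodule of $\Nb$, it follows that
$\delta$ vanishes in multidegree $\jj$. This contradicts
$\rho\circ\delta\neq0$ and proves the claim.

Thus $\jj=(e,\dots,e,j-ke)$, and
\[
H^1_\jj(\Nb_{[0,0]})=K\otimes E\otimes\Lambda^{j-ke}V_k .
\]
The space $V_k$ acts by zero on $\Nb_{[0,i)}$ for $i\leq k-1$. Hence the
classes in $\mathcal R\otimes\Lambda^{j-ke}V_k$ lift to $H^1_\jj(\Nb)$
and are killed by $\delta$. By Propositions~\ref{prop:ends}(2)
and~\ref{prop:generation}, there are $y$ and $z$ such that
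\begin{equation}\label{eq:nonzero}
\Theta\bigl(f^{(d)}_{y,z}\otimes\Lambda^{j-e}V_1\bigr)\neq0 .
\end{equation}

We now return to the undegenerated complex. The space $V_1$ acts by zero
on $N/I$. So $H^1_j(N/I)$ has a $P$-stable filtration, increasing with
$s$, whose quotients are
\[
K^1_s(n-1,e-2;d)\otimes\Lambda^{j-s}V_1 .
\]
These vanish for $s<e$ by \eqref{eq:weightone}. The term with $s=e$ is
therefore a $P$-submodule, and $\Theta$ restricts to a $P$-linear map
\[
K\otimes\ch{x^{j-e}}\otimes\Lambda^{j-e}(S^{d-1}U)
\longrightarrow\ch{x}\otimes K^2_j(n,b;d).
\]
By \eqref{eq:yweight} and \eqref{eq:stable}, the weight of
$f^{(d)}_{y,z}$ in $y$ is at least $j-e$. Lemma~\ref{lem:weights} now
contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of Theorems A and B]
For $b\geq-1$, assertion (1) is Proposition~\ref{prop:exact}. For $b=-2$,
the relations \eqref{eq:sheaf} and \eqref{eq:weightone} give
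\[
\phi_2(n,-2;d)=\phi_1(n,d-2;d)+1\geq d+1=\Phi_2(-2;d).
\]

By (1) and Corollary~\ref{cor:defect}, the defect $\epsilon_3(n,b;d)$ is
bounded for $n\geq3$ and $b\geq-3$. Summing the inequality of that
corollary over $d$ and using induction on $q$, we obtain
$\epsilon_q(n,b;d)=O(d^{q-3})$ for $3\leq q\leq n$ and $b\geq-q$. This is
assertion (2).

For (3), suppose that $K_{p,q}(n,b;d)\neq0$. Apply \eqref{eq:duality},
and then Proposition~\ref{prop:leading} in weight $n+1-q$ with $\mu=1$.
The result is
\[
\binom{d+n}{n}-p-q\ \geq\ \binom{d-c}{n-q}
=\binom{d+n-q}{n-q}-O(d^{n-q-1}),
\]
as required.

Theorem~B is the combination of Theorems~\ref{thm:nonvanishing}
and~\ref{thm:main}. For Theorem~A, take $b=0$, so that
$\Phi_2(0;d)=3d$. For $d\gg0$ and $p\leq3d-3$ we have
$K_{p,2}(n,0;d)=0$ by (1). In the same range $K_{p,q}(n,0;d)=0$ for
$3\leq q\leq n$ by \eqref{eq:order}, and for $q>n$ by \eqref{eq:sheaf}.
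Thus $N_{3d-3}$ holds. Property $N_{3d-2}$ fails by \cite{OP}, or by
Theorem~\ref{thm:nonvanishing}.
\end{proof}

\end{document}
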